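\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\s}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\bw}{\bar w}
\newcommand{\tz}{\tilde z}
\DeclareMathOperator{\argmin}{argmin}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The phase transition of the Lasso is universal\\ inside its critical window}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The probability that Basis Pursuit recovers a given sign pattern is also the
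probability that the Lasso error stays bounded over all regression vectors with
that pattern. For Gaussian designs it climbs from 0 to 1 in a window of about
$\sqrt n$ observations. For other designs with iid entries, the transition was
known to have the same location to first order. We prove that the whole curve is
asymptotically the same. This holds for every centered sub-exponential
distribution in the proportional regime, and down to sparsity polylogarithmic in
the dimension if the third moment vanishes.

The result follows from a central limit theorem for the number of random linear
equations needed to reduce an arbitrary closed convex cone to $\{0\}$. The
distribution of the entries enters through two explicit terms: the skewness
shifts the window and the kurtosis changes its width. Both terms are negligible
for the L1 descent cone, but universality fails for other cones. The proof adds
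one equation at a time and shows that the statistical dimension of the remaining
cone, plus the number of equations, is nearly a martingale.
\end{abstract}

\section{Introduction}
A response $y=Xb^*+\eps\in\R^n$ is observed with a design $X\in\R^{n\times p}$,
and $b^*$ is estimated by the Lasso
\begin{equation}\label{lasso}
\hat b\in\argmin_{b\in\R^p}\ \tfrac12\|y-Xb\|_2^2+\lambda\sqrt n\|b\|_1 .
\end{equation}
We take $X=Z\Sigma^{1/2}$, where $Z$ has iid standardized entries that need not
be Gaussian. Let $\s=\sgn(b^*)$ have support $S$ of size $k$, and set
\begin{equation}\label{Pn}
K_\s=\{h\in\R^p:\s^Th+\|h_{S^c}\|_1\le0\},
\qquad
P_n=\P\bigl(K_\s\cap\ker X=\{0\}\bigr).
\end{equation}
Without noise, $P_n$ is the probability that $b^*$ is the unique solution of
Basis Pursuit \cite{CRPW}. With noise, the arguments of Bellec \cite{Bellec} tie
the same event to the boundedness of the Lasso error over all amplitudes of
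$b^*$ (see Proposition~\ref{prop}). What is known about $P_n$ falls into two
groups, according to the distribution of $Z$.

For Gaussian $Z$ the picture is complete. There is a phase transition
\cite{Donoho}, located at the statistical dimension $\delta$ of the cone
$\Sigma^{1/2}K_\s$ and of width $O(\sqrt\delta)$ \cite{ALMT}. Goldstein, Nourdin
and Peccati \cite{GNP} showed that such transitions follow a normal distribution
function. In the proportional regime, the same threshold separates bounded from
unbounded Lasso risk \cite{MM,CMW}, and hence sparse from dense Lasso estimates
\cite{Bellec}. The description of the window rests on the kinematic formula of
conic integral geometry, which requires $\ker Z$ to be rotationally invariant.

For non-Gaussian $Z$, Donoho and Tanner \cite{DT} compared success frequencies
across matrix ensembles at the same $(k,n,p)$. They found discrepancies that
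decay with the problem size, and put forward the hypothesis of universality.
Bayati, Lelarge and Montanari \cite{BLM} proved universality of the location of
the L1 transition for a class of matrices with independent entries. Oymak and
Tropp \cite{OT} located the transition at $\delta+o(p)$ for general cones with
$\delta$ proportional to $p$ and symmetric entries with a few moments. Later
works cover other designs and estimators \cite{ASH,HS,DSL}. These are first-order
results: they determine $P_n$ where it tends to 0 or 1. To our knowledge, the
inside of the window was understood only for special cones such as the orthant,
where a symmetry gives a distribution-free formula \cite{Wendel}.

\subsection*{Contributions}
Let $P_n^{\rm Gauss}$ be the value of $P_n$ for Gaussian $Z$. For $\Sigma=I_p$,
sub-exponential entries and $k/p$ bounded away from 1, Theorem~\ref{thm:lasso}
shows that
\begin{equation}\label{main}
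\sup_{n\ge1}\,\bigl|P_n-P_n^{\rm Gauss}\bigr|\to0 .
\end{equation}
No further condition is needed if $k$ is proportional to $p$. If the third moment
of the entries vanishes, as for random signs, it suffices that $k$ exceed a power
of $\log p$. This proves the universality of success probabilities observed in
\cite{DT}, for centered iid sub-exponential ensembles.

The main results, Theorems~\ref{thm:main} and~\ref{thm:skew}, concern
\emph{every closed convex cone}. They give a normal transition curve with explicit
center and variance, and they add two things to \eqref{main}. First, the shape of
the curve is not universal in general, and the defect is computed. For the
second-order cone, random signs give half the Gaussian variance. Second,
Theorem~\ref{thm:main} depends on the ambient dimension only through $\log p$, so
it also locates the transition of cones with $\delta\ll p$, which \cite{OT} does
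not cover.

We do not treat heavy tails or structured ensembles such as Fourier matrices, and
the exponents in our error bounds are not claimed to be sharp.

\section{The number of equations needed to reduce a convex cone to $\{0\}$ is
asymptotically normal}

\begin{assumption}\label{ass}
The rows $z_1,z_2,\dots\in\R^p$ of $Z$ have iid entries distributed as $\zeta$,
where $\E\zeta=0$, $\E\zeta^2=1$ and $\E e^{|\zeta|/\nu}\le2$ for some
$\nu\ge1$. We write $\kappa_3=\E\zeta^3$, $\kappa_4=\E\zeta^4-3$ and
$\Lambda=\nu\log(ep)$.
\end{assumption}

For a closed convex cone $K\subset\R^p$, let
\[
K_n=K\cap z_1^\perp\cap\dots\cap z_n^\perp,\qquad N=\min\{n:K_n=\{0\}\}.
\]
Let $\Pi$ be the projection onto $K$, $Q(x)=\|\Pi(x)\|_2^2$ and
$g\sim N(0,I_p)$. Define
\begin{equation}\label{defs}
\delta=\E Q(g),\qquad \bw=\E\Pi(g),\qquad v=\Var Q(g)-2\delta,\qquad
v_*=v+\kappa_4\frac{\|\bw\|_4^4}{\delta}.
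\end{equation}
We write $\delta(K)$, $v_*(K)$ and so on when the cone varies, and set these to 0
for $K=\{0\}$. Any other cone has $\delta\ge1/2$. The numbers $\delta$ and $v$ are
the mean and variance of the conic intrinsic volumes of $K$ \cite{MT}. Since
$\nabla Q=2\Pi$, the Gaussian Poincar\'e inequality gives $\Var Q(g)\le4\delta$.
Also $\|\bw\|_2^2\le\delta$, so $|v_*|\le(2+|\kappa_4|)\delta$. Let $\Phi$ be the
standard normal distribution function.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold with $\kappa_3=0$. There is an absolute constant
$C$ such that, for every closed convex cone $K\ne\{0\}$,
\begin{equation}\label{moments}
|\E N-\delta|\le C\Lambda^C\delta^{1/3},\qquad
\bigl|\E(N-\delta)^2-v_*\bigr|\le C\Lambda^C\delta^{5/6}.
\end{equation}
If $v_*>0$, then
\begin{equation}\label{BE}
\sup_{n}\Bigl|\P(K_n=\{0\})-\Phi\Bigl(\frac{n-\delta}{\sqrt{v_*}}\Bigr)\Bigr|
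\le C\Lambda^C\Bigl(\frac{\delta^{5/6}}{v_*}\Bigr)^{1/3}.
\end{equation}
\end{theorem}

Skewness moves the center of the window. Set
\begin{equation}\label{beta}
W=\sum_{j=1}^p\bw_j^3,\qquad B=\sum_{j=1}^p\E[(g_j^2-1)\Pi_j(g)],\qquad
\beta=\frac{\kappa_3^2\,WB}{3\delta^2}.
\end{equation}

\begin{theorem}\label{thm:skew}
Let the law of $\zeta$ be fixed and satisfy Assumption~\ref{ass}. For any sequence
of closed convex cones $K\subset\R^p$ with $p\to\infty$ and
$v_*\ge p/(\log p)^{O(1)}$,
\[
\sup_n\Bigl|\P(K_n=\{0\})-\Phi\Bigl(\frac{n-\delta+\beta}{\sqrt{v_*}}\Bigr)\Bigr|\to0 .
\]
\end{theorem}

For example, let $K=\{h:h_1\ge\|(h_2,\dots,h_p)\|_2\}$ and
$r=\|(g_2,\dots,g_p)\|_2$. Outside an exponentially unlikely event,
$\Pi_1(g)=(g_1+r)/2$ and $Q(g)=(g_1+r)^2/2$. Hence $\delta\sim p/2$, $v\sim p/2$,
$\bw\sim(\sqrt p/2)e_1$ and $v_*\sim p/2+\kappa_4p/8$. The variance of the window
is asymptotic to $p/2$ for Gaussian entries and to $p/4$ for random signs.

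We prove Theorem~\ref{thm:main} in this section, and Theorem~\ref{thm:skew} in
Appendix~\ref{app:skew}.

\paragraph{Notation.}
We write $Y=\tO(b)$ if $\|Y\|_{L^r}\le C_r\Lambda^{C_r}b$ for every $r\ge1$, with
$C_r$ depending only on $r$. Such bounds can be multiplied, by H\"older's
inequality. For numbers, $a\lesssim b$ means $a\le C\Lambda^Cb$. Expectation over
$g$ alone is $\E_g$.

\paragraph{Reduction to bounded entries.}
For a unit vector $u$ we have $\P(z_1^Tu\ne0)\ge1/\E(z_1^Tu)^4\ge c\nu^{-4}$.
Each new row therefore raises the rank with at least this probability until the
rank is $p$, and $\|N\|_{L^r}\le C_r\nu^4p$. Theorem~\ref{thm:main} is thus
trivial if $p\le C\nu^4$. Otherwise, replace $\zeta$ by
$\zeta1\{|\zeta|\le C\Lambda\}$, which changes its law and its first four moments
by $O(p^{-20})$. Mixing in atoms at $\pm1,\pm2$ of total mass $O(p^{-20})$
restores the first and third moments. Rescaling restores the variance and does not
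affect $N$. Couple the first $p^3$ rows of the two matrices. The two values of $N$
then agree with probability $1-O(p^{-10})$, and by Cauchy--Schwarz their first two
moments differ by $O(1/p)$. So we assume from now on that
\[
|\zeta|\le L,\qquad L\le C\Lambda .
\]

The proof follows $\delta(K_n)$ as $n$ grows. Consider one step. Let $K\ne\{0\}$,
$m=\delta(K)$, and let $z$ be a row independent of $g$. Primes refer to the cone
$K'=K\cap z^\perp$. Set
\[
a=z^T\Pi(g),\qquad \xi=Q(g)-Q'(g)\ge0 .
\]
Gaussian concentration and Hoeffding's inequality give
\begin{equation}\label{basic}
Q(g)=m+\tO(\sqrt m),\qquad \|\Pi(g)-\bw\|_\infty=\tO(1),\qquad a=\tO(\sqrt m).
\end{equation}

\begin{lemma}\label{lem:key}
Let $\kappa_3=0$. Then $\xi=\tO(1)$ and $\|\xi-a^2/m\|_{L^2}\lesssim m^{-1/3}$.
If $\psi(g)$ is one of $1$, $g_j$ or $(Q(g)-m)/\sqrt m$, then
\begin{equation}\label{key}
\E[\psi(g)\xi]=\E\psi(g)+\frac1m\E[\nabla\psi(g)^T\Pi(g)]+\tO(m^{-2/3}).
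\end{equation}
\end{lemma}

Appendix~\ref{app:key} contains the proof. The approximation $\xi\approx a^2/m$
is of the leave-one-out type familiar from \cite{EK}. Its natural error is
$m^{-1/2}$, which over $\delta$ steps adds up to the width of the window. The
point of \eqref{key} is that the error is smaller on average.

\begin{lemma}\label{lem:step}
Let $\kappa_3=0$, $\Delta=\delta(K')-\delta(K)+1$ and $\Theta=v_*(K')-v_*(K)$. Then
\[
\Delta=\tO(1),\qquad |\E\Delta|\lesssim m^{-2/3},\qquad
|\E[\Delta^2+\Theta]|\lesssim m^{-1/6},\qquad \|\Theta\|_{L^2}\lesssim m^{1/6}.
\]
\end{lemma}

\begin{proof}
Since $\Delta=1-\E_g\xi$, the first two claims follow from Lemma~\ref{lem:key}
with $\psi=1$.

Let $\psi$ be centered with $\|\psi(g)\|_{L^2}\lesssim1$. Then
$\E_g[\psi a^2]=z^TMz$, where $M=\E[\psi\,\Pi\Pi^T]$. For symmetric $H$ with
$\|H\|_{op}\le1$, the Poincar\'e inequality gives
$|\tr(HM)|=|\Cov(\psi,\Pi^TH\Pi)|\lesssim\sqrt m$. So the nuclear norm of $M$ is
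$\lesssim\sqrt m$, and $z^TMz=\tO(\sqrt m)$. With Lemma~\ref{lem:key},
\begin{equation}\label{centered}
\bigl\|\E_g[\psi\xi]\bigr\|_{L^2}\lesssim m^{-1/3}.
\end{equation}

We treat the two terms of $v_*$ in turn. Put $U=\|\bw\|_4^4$. By definition,
\[
v'-v=-2\E_g[(Q-m)\xi]+\Var_g\xi+2\E_g\xi ,
\]
which has $L^2$ norm $\lesssim m^{1/6}$ by \eqref{centered}. By \eqref{key},
$\E[(Q-m)\xi]=2+\tO(m^{-1/6})$. By \eqref{basic},
\[
\E a^4=3\E Q^2+\kappa_4\E\|\Pi(g)\|_4^4=3m^2+\kappa_4U+\tO(m^{3/2}).
\]
Hence $\E\Delta^2+\E\Var_g\xi=\E(\xi-1)^2=2+\kappa_4U/m^2+\tO(m^{-1/3})$, and
\begin{equation}\label{vpart}
\E[\Delta^2+v'-v]=\kappa_4U/m^2+\tO(m^{-1/6}).
\end{equation}

Integration by parts gives $\bw=\frac12\E[gQ(g)]$, so
$d=\bw'-\bw=-\frac12\E_g[g\xi]$. Bessel's inequality, \eqref{key} and
\eqref{centered} give, respectively,
\begin{equation}\label{d}
\|d\|_2=\tO(1),\qquad \E d_j=-\frac{\bw_j}{2m}+\tO(m^{-2/3}),\qquad
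\|d_j\|_{L^2}\lesssim m^{-1/3}.
\end{equation}
Now $U'-U=4\sum_j\bw_j^3d_j+O(\sum_j\bw_j^2d_j^2+\|d\|_2^4)$ and
$\|\bw\|_3^3\le m^{3/2}$. Thus $\E[U'-U]=-2U/m+\tO(m^{5/6})$ and
$\|U'-U\|_{L^2}\lesssim m^{7/6}$. Write $m'=\delta(K')$ and, with $0/0=0$,
\[
\frac{U'}{m'}-\frac Um=\frac{U'-U}{m}+\frac{U'}{m'}\cdot\frac{1-\Delta}{m}.
\]
Since $U'/m'\le m$, this has $L^2$ norm $\lesssim m^{1/6}$. We may therefore
replace $U'/m'$ by $U/m$ in the last term, at a cost $\lesssim m^{-5/6}$ in mean.
The mean of the display is then $-U/m^2+\tO(m^{-1/6})$. Multiply by $\kappa_4$
and add \eqref{vpart}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, bounds \eqref{moments}]
Let $m_n=\delta(K_n)$, and let $\Delta_n,\Theta_n$ be the increments of
Lemma~\ref{lem:step} from $K_n$ to $K_{n+1}$. The lemma applies conditionally on
$z_1,\dots,z_n$; write $\E_n$ for this conditional expectation. Choose
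$m_\star=C\Lambda^C$ so that $\E_n[m_n-m_{n+1}]\ge1/2$ whenever $m_n\ge m_\star$,
and let $T=\min\{n:m_n<m_\star\}$. For $0\le\theta<1$ we have
$m_n^{-\theta}(m_n-m_{n+1})\le\int_{m_{n+1}}^{m_n}x^{-\theta}dx$. Hence, for every $i$,
\begin{equation}\label{sum}
\E_i\sum_{i\le n<T}m_n^{-\theta}\le\frac{2\delta^{1-\theta}}{1-\theta}.
\end{equation}
Expanding the square and using \eqref{sum} twice shows that
$\sum_{n<T}m_n^{-\theta}$ also has $L^2$ norm $O(\delta^{1-\theta})$.

The escape theorem for sub-Gaussian matrices \cite[Theorem 9.4.7]{Ver} states that
$n\ge CL^4m_\star$ fresh rows reduce a cone of statistical dimension at most
$m_\star$ to $\{0\}$, with probability at least $1-2e^{-cn/L^4}$. So $N-T=\tO(1)$.
Since $\sum_{n<T}\Delta_n=T+m_T-\delta$,
\begin{equation}\label{Ndec}
N-\delta=\sum_{n<T}\Delta_n+\tO(1).
\end{equation}
By Lemma~\ref{lem:step} and \eqref{sum}, the drift $\sum_{n<T}\E_n\Delta_n$ has
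$L^2$ norm $\lesssim\delta^{1/3}$. This proves the first bound. The martingale
part has second moment
\[
\E\sum_{n<T}\bigl(\Delta_n^2-(\E_n\Delta_n)^2\bigr)
=-\E\sum_{n<T}\Theta_n+\tO(\delta^{5/6})=v_*(K)+\tO(\delta^{5/6}),
\]
because $|v_*(K_T)|\lesssim1$. Its cross term with the rest of \eqref{Ndec} is
$\lesssim\delta^{1/2}\delta^{1/3}$. This proves the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, bound \eqref{BE}]
The second bound in \eqref{moments}, applied to each subcone of $K$, shows that
$v_*(K_n)\ge-\omega$ for all $n$, where $\omega=C\Lambda^C\delta^{5/6}$. For
$u^2\le1/\omega$, the variables
\[
\Psi_n=\exp\bigl(\mathrm iu(n+m_n-\delta)-u^2v_*(K_n)/2\bigr)
\]
are therefore bounded by $e^{1/2}$. Taylor's formula gives
\begin{equation}\label{taylor}
\Psi_{n+1}-\Psi_n=\Psi_n\Bigl(\mathrm iu\Delta_n-\frac{u^2}2(\Delta_n^2+\Theta_n)\Bigr)
+O\bigl(|u|^3|\Delta_n|^3+|u|^3|\Delta_n\Theta_n|+u^4\Theta_n^2\bigr).
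\end{equation}
Sum over $n<T$ and apply Lemma~\ref{lem:step} and \eqref{sum}:
\[
|\E\Psi_T-\Psi_0|\lesssim|u|\delta^{1/3}+u^2\delta^{5/6}+|u|^3\delta^{7/6}+u^4\delta^{4/3}.
\]
As $|u|\le\delta^{-5/12}$, the last two terms are dominated by the second.
Moreover $\E|\Psi_T-e^{\mathrm iu(N-\delta)}|\lesssim|u|$. Thus
\[
\bigl|\E e^{\mathrm iu(N-\delta)}-e^{-u^2v_*/2}\bigr|\lesssim|u|\delta^{1/3}+u^2\delta^{5/6}.
\]
By Esseen's smoothing inequality, for any $u_0\le\omega^{-1/2}$ the left side of
\eqref{BE} is $\lesssim u_0\delta^{1/3}+u_0^2\delta^{5/6}+1/(u_0\sqrt{v_*})$. Take
$u_0=(\delta^{5/6}\sqrt{v_*})^{-1/3}$, which is allowed unless \eqref{BE} is
trivial. The last two terms then equal $(\delta^{5/6}/v_*)^{1/3}$. They dominate
the first because $v_*\lesssim\delta$.
\end{proof}

\section{The phase transition in \cite{MM,CMW,Bellec} inside its critical window}

We return to $X=Z\Sigma^{1/2}$ and the probability $P_n$ in \eqref{Pn}. The
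quantities \eqref{defs} and \eqref{beta} now refer to $K=\Sigma^{1/2}K_\s$, so
that $P_n=\P(K_n=\{0\})$. In this section, constants may depend on the numbers
$\kappa$ and $c$ below.

\begin{theorem}\label{thm:lasso}
Let Assumption~\ref{ass} hold, let $\kappa^{-1}I_p\preceq\Sigma\preceq\kappa I_p$,
and let $c\in(0,1)$. There is $C=C(\kappa,c)$ such that, if
$C\Lambda^C\le k\le(1-c)p$, then $k\lesssim v_*\lesssim k$ and the following hold.
\begin{enumerate}
\item[(i)] If $\kappa_3=0$, then
$\sup_n|P_n-\Phi((n-\delta)/\sqrt{v_*})|\le C\Lambda^Ck^{-1/18}$.
\item[(ii)] If the law of $\zeta$ is fixed, $k\ge cp$ and $p\to\infty$, then
$\sup_n|P_n-\Phi((n-\delta+\beta)/\sqrt{v_*})|\to0$.
\item[(iii)] If $\Sigma=I_p$, then (i) and (ii) hold with $P_n^{\rm Gauss}$ in
place of the normal distribution function.
\end{enumerate}
\end{theorem}

The next subsection explains what $P_n$ means for the Lasso. The one after it
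proves the theorem.

\subsection{From the kernel of the design to bounded Lasso error}

The following is a qualitative form of Propositions 1 and 2 of \cite{Bellec}.
Here ``bounded'' means a finite supremum for the given design. No bound uniform in
$n$ is asserted inside the window.

\begin{proposition}\label{prop}
Fix $X$, $\eps$ and $\lambda>0$. The supremum of $\|\hat b-b^*\|_2$ over all $b^*$
with $\sgn(b^*)=\s$ and all solutions $\hat b$ of \eqref{lasso} is finite if and
only if $K_\s\cap\ker X=\{0\}$.
\end{proposition}

\begin{proof}
Let $F(h)=\frac12\|\eps-Xh\|_2^2+\lambda\sqrt n(\s^Th+\|h_{S^c}\|_1)$. The Lasso
objective at $b^*+h$ is at least $F(h)+\lambda\sqrt n\|b^*\|_1$, with equality if
$\|h\|_\infty\le\min_{j\in S}|b_j^*|$. So every error vector lies in the closed
convex set $\{F\le F(0)\}$. This set does not depend on $b^*$, and it is bounded
if its recession cone $K_\s\cap\ker X$ is $\{0\}$.

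Conversely, let $0\ne h\in K_\s\cap\ker X$ and suppose that all errors have norm at
most $r$. Take $b^*=(r+1)\s$. Since $F$ is nonincreasing in the direction $h$,
moving a solution in that direction yields a solution with error $r+1$, a
contradiction.
\end{proof}

\subsection{From the geometry of the L1 cone to the width of the window}

We use a lower bound on $v$ in terms of $\bw$; bounds of this kind appear in
\cite{GNP}. For every cone,
\begin{equation}\label{vlow}
v\ge\|\bw\|_2^2 .
\end{equation}
Indeed, let $D$ be the Jacobian of $\Pi$ at $g$, so that $0\preceq D\preceq I_p$,
and let $Y=g^T\Pi(g)-\tr D=Q-\tr D$. Stein's formula gives $\E Y=0$,
$\E[QY]=2\delta$ and $\E[gY]=\bw$. Its second-order version \cite{BZ} gives
$\E Y^2=\delta+\E\tr D^2\le2\delta$. Hence $\Var(\tr D)\le v$ and
$\E[g\tr D]=\bw$, and \eqref{vlow} follows from Bessel's inequality.

\begin{proof}[Proof of Theorem~\ref{thm:lasso}]
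The cone $K$ contains the subspace $E=\Sigma^{1/2}\{h:h_{S^c}=0,\ \s^Th=0\}$, of
dimension $k-1$. Let $P$ be the projection onto $E^\perp$. Then $K=E\oplus PK$, and
the cone $PK$ has the same $v$ and $\bw$ as $K$. Its statistical dimension is
$\delta_0=\delta-k+1$. Let $w_0$ be the projection of $g$ onto $PK$.

We first bound $\delta_0$ from below. Take $J\subset S^c$ of size
$r=\min(k,p-k)\ge ck$. For a unit vector $h$ supported on $J$, the vector
$h-\sqrt r\,\s/k$ lies in $K_\s$ and has norm at most $\sqrt2$. Also
$\|P\Sigma^{1/2}h\|_2\ge\kappa^{-1/2}$. Therefore
\[
\E\|w_0\|_2\ge(2\kappa)^{-1/2}\,\E\|(\Sigma^{1/2}Pg)_J\|_2\gtrsim\sqrt k,
\qquad\text{so}\qquad \delta_0\gtrsim k .
\]

Next write $w_0=P\Sigma^{1/2}h$ with $h\in K_\s$, and let
$u=-\Sigma^{-1/2}\s\in E^\perp$. Then $u^Tw_0=-\s^Th\ge\|h_{S^c}\|_1$ and
$w_0=P\Sigma^{1/2}(h_{S^c}+(\s^Th)\s/k)$. It follows that
\[
\|w_0\|_2^2=g^Tw_0\le M\,u^Tw_0,\qquad
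M=\|\Sigma^{1/2}Pg\|_\infty+|\s^T\Sigma^{1/2}Pg|/k .
\]
Thus $\|w_0\|_2\le M\sqrt{\kappa k}$ and $\delta\lesssim k$. Take expectations in
the same display and split according to whether $M\le C\sqrt{\log(ep)}$. Since
$u^Tw_0\ge0$, this gives $\delta_0\lesssim u^T\bw+1$. For $k\ge C\Lambda^C$ we get
$\|\bw\|_2\gtrsim\sqrt k$, and $v\gtrsim k$ by \eqref{vlow}.

It remains to check that a negative $\kappa_4$ cannot cancel $v$. Rotate $PK$ so
that $\bw$ lies on the first axis, and apply \eqref{moments} to the rotated cone
with random signs, for which $\kappa_4=-2$. This yields
$2\|\bw\|_2^4/\delta_0\le v+\tO(k^{5/6})$. Every law has $\kappa_4\ge-2$, so
\[
v_*\ge v-\frac{2\|\bw\|_2^4}{\delta}\ge\frac{k-1}{\delta}\,v-\tO(k^{5/6})\gtrsim k .
\]
Parts (i) and (ii) now follow from Theorems~\ref{thm:main} and~\ref{thm:skew}.

If $\Sigma=I_p$, the symmetries of $K_\s$ make $\bw$ a multiple of $\s$. Then
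$\|\bw\|_4^4\le\delta^2/k$ and $|W|\le\delta^{3/2}/\sqrt k$. Since
$|B|\lesssim\delta$ by \eqref{B}, we get $|v_*-v|\lesssim1$ and $|\beta|\lesssim1$.
Comparing with (i) for Gaussian entries proves (iii).
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:key}}\label{app:key}

The function $Q$ is convex. The Jacobian of $\Pi$ exists almost everywhere and
lies between $0$ and $I_p$. Moreover $x^T\Pi(x)=Q(x)$ and
$\|\Pi(x)-\Pi(x')\|_2^2\le(x-x')^T(\Pi(x)-\Pi(x'))$. We use Meyer's inequality
\cite[Section 1.5]{Nualart}: for a Sobolev vector field $F$ and $r\ge2$,
\begin{equation}\label{meyer}
\|g^TF(g)-\dv F(g)\|_{L^r}\le C_r\bigl\|\,\|F(g)\|_2+\|\nabla F(g)\|_F\,\bigr\|_{L^r}.
\end{equation}

The lemma is trivial if $m\le C\Lambda^C$, so assume the opposite. Let
$t_0=L\log(ep)/\sqrt m$. For $|t|\le t_0$ put
\[
g_t=g+tz,\qquad w=\Pi(g_t),\qquad D=\nabla\Pi(g_t),\qquad A_t=z^Tw .
\]
The map $t\mapsto A_t=\frac12\frac{d}{dt}Q(g_t)$ is Lipschitz and nondecreasing,
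with $A_0=a$ and derivative $z^TDz$ almost everywhere. All estimates below are
uniform in $|t|\le t_0$.

The matrix $D$ depends discontinuously on $z$. We avoid this difficulty by
conditioning on $g_t$, the Gaussian observation of $z$ that also underlies
stochastic localization \cite{Eldan}. This fixes $w$ and $D$ and leaves the
entries of $z$ independent.

\paragraph{Step 1: the conditional law of $z$.}
Given $g_t$, the law of $z_j$ has density proportional to
$x\mapsto\exp(tg_{t,j}x-t^2x^2/2)$ with respect to the law of $\zeta$. This density
is $1+tg_{t,j}x+\tO(1/m)$, uniformly in $j$ and $|x|\le L$. Let $\mu=\E[z\mid g_t]$
and $\tz=z-\mu$. Uniformly in $j$,
\begin{equation}\label{post}
\sigma_j^2:=\E[\tz_j^2\mid g_t]=1+\kappa_3tg_{t,j}+\tO(1/m),\qquad
\E[\tz_j^3\mid g_t]=\kappa_3+\tO(m^{-1/2}).
\end{equation}
Recall that $\kappa_3=0$ in this appendix.

Let $\zeta^*\in[-L,L]$ have the zero-bias law of $\zeta$ \cite{GR}, defined by
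$\E[\zeta h(\zeta)]=\E h'(\zeta^*)$. Then $\E\zeta^*=\kappa_3/2=0$. Let $f$ and $Rf$
be the densities of $g_1+t\zeta$ and $g_1+t\zeta^*$. Explicitly,
\[
R(x)=\frac{\E\exp(tx\zeta^*-t^2\zeta^{*2}/2)}{\E\exp(tx\zeta-t^2\zeta^2/2)},
\]
so that $\max_j|R(g_{t,j})-1|=\tO(1/m)$ and $|R'|\le2|t|LR$. The definition of
$\zeta^*$ gives $\mu_j=-t\,((Rf)'/f)(g_{t,j})$, while
$\E[g_j\mid g_t]=-(f'/f)(g_{t,j})$. Regard $F_j=R(g_{t,j})w_j$ as a function of $g$
for fixed $z$. These two formulas yield
\begin{equation}\label{tweedie}
\mu^Tw=t\sum_jR(g_{t,j})D_{jj}+t\,\E[g^TF-\dv F\mid g_t].
\end{equation}

\paragraph{Step 2: a priori estimates.}
Let $q(t)=\E Q(g_t)\ge m$. The function $\|\Pi(\cdot)\|_2$ is convex and
1-Lipschitz. Talagrand's inequality in $z$ \cite[Theorem 5.2.16]{Ver} and Gaussian
concentration in $g$ give $\|w\|_2=\sqrt q+\tO(1)$. By monotonicity of $A_t$,
\[
g^Tw=\|w\|_2^2-tA_t\le\|w\|_2^2+|ta| .
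\]
Since $\|D\|_F^2\le\tr D$, inequality \eqref{meyer} for the field $w$ gives
$\|\tr D\|_{L^r}\le\tO(q)+C_r\|\tr D\|_{L^r}^{1/2}$. Thus $\tr D=\tO(q)$.

Stein's formula and the expectation of \eqref{tweedie} give
\[
\E\tr D=q-t\,\E A_t\le q,\qquad \E A_t=t\bigl(\E\tr D+\tO(q/m)\bigr).
\]
So $|dq/dt|=2|\E A_t|\le4|t|q$, and $q=m+\tO(1)$. Consequently
\begin{equation}\label{means}
\E\tr D=m+\tO(1),\qquad \E A_t=t(m+\tO(1)).
\end{equation}
By \eqref{meyer}, both $g^TF-\dv F$ and $g^Tw-\tr D$ are $\tO(\sqrt m)$. Then
\eqref{tweedie} gives $\mu^Tw=\tO(\sqrt m)$, and Hoeffding's inequality given $g_t$
shows that $A_t=\mu^Tw+\tz^Tw=\tO(\sqrt m)$. We obtain in turn
\begin{equation}\label{conc}
\tr D=m+\tO(\sqrt m),\qquad \mu^Tw=tm+\tO(1),\qquad \tz^TD\tz=m+\tO(\sqrt m),
\end{equation}
the last by the Hanson--Wright inequality given $g_t$. Since
$Q(g_t)-Q(g)=2\int_0^tA_s\,ds$ and $\|w-\Pi(g)\|_2^2\le t(A_t-a)$, we also have
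\begin{equation}\label{move}
Q(g_t)-Q(g)=\tO(1),\qquad \|w-\Pi(g)\|_2=\tO(1).
\end{equation}

\paragraph{Step 3: an exact formula for $\xi$.}
By Moreau's decomposition, $Q$ is the squared distance to the polar cone $K^\circ$.
The polar of $K'$ is the closure of $K^\circ+\R z$. Hence
$Q'(g)=\inf_{t\in\R}Q(g_t)$.

Let $\Omega=\{A_{-t_0}<0<A_{t_0}\}$. By \eqref{conc}, Hoeffding's inequality given
$g_{\pm t_0}$, and the choice of $t_0$, we have $\P(\Omega^c)=\tO(m^{-r})$ for every
fixed $r$. Let $\varphi_t(x)=\max(-\sgn(t)x,0)$. On $\Omega$, the function
$\varphi_t(A_t)$ equals $|A_t|$ between $0$ and a minimizer of $Q(g_t)$, and
vanishes elsewhere. Therefore, with all integrals over $[-t_0,t_0]$,
\[
\xi=2\int\varphi_t(A_t)\,dt,\qquad a^2=2\int\varphi_t(A_t)\,z^TDz\,dt
\qquad\text{on }\Omega .
\]
Put $\hat A_t=A_t/\sqrt m$ and define $\rho_1,\rho_2$ by
\begin{equation}\label{split}
\xi-\frac{a^2}m=\rho_1+\rho_2,\qquad
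\rho_1=-\frac2{\sqrt m}\int\varphi_t(\hat A_t)\,(\tz^TD\tz-m)\,dt .
\end{equation}
By \eqref{conc}, $\rho_1=\tO(m^{-1/2})$. Off $\Omega$, the contribution of $\rho_2$
to any moment is negligible. On $\Omega$ we have $\varphi_t(A_t)\le|a|$, so
\[
|\rho_2|\le\frac{2|a|J}{m},\qquad J=\int|z^TDz-\tz^TD\tz|\,dt .
\]

We bound $J$ in two ways. First, $J\le A_{t_0}-A_{-t_0}+\int\tz^TD\tz\,dt=\tO(\sqrt m)$.
So $\rho_2$ and $\xi$ are $\tO(1)$. Second, $z^TDz-\tz^TD\tz=2\tz^TD\mu+\mu^TD\mu$,
where the first term is conditionally centered and the second is nonnegative. By
\eqref{post} and \eqref{means},
\[
\int\E[\mu^TD\mu]\,dt=\E[A_{t_0}-A_{-t_0}]-\int\E[\tz^TD\tz]\,dt\lesssim m^{-1/2}.
\]
Also $\E[|\tz^TD\mu|\mid g_t]\le2L\|D\mu\|_2\le L(1+\mu^TD\mu)$. Thus
$\E J\lesssim m^{-1/2}$.

Let $V=\tO(1)$. Splitting according to whether $|Va|/\sqrt m\le m^{1/3}$, an event
whose complement has probability $\tO(m^{-r})$ for every $r$, we get
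\begin{equation}\label{rho2}
\E|V\rho_2|\lesssim m^{-2/3}.
\end{equation}
The choice $V=\rho_2$ proves $\|\xi-a^2/m\|_{L^2}\lesssim m^{-1/3}$. For
\eqref{key}, it remains to compute $\E[\psi\rho_1]$.

\paragraph{Step 4: decoupling the linear and quadratic forms.}
For $\eta\in(0,1)$, let $\varphi$ be a mollification of $\varphi_t$ with
$\|\varphi-\varphi_t\|_\infty\le\eta$ and
$\|\varphi^{(i)}\|_\infty\le C\eta^{1-i}$ for $1\le i\le4$. Put $\hat w=w/\sqrt m$.
We claim that
\begin{equation}\label{cov}
\Cov\bigl(\varphi(\hat A_t),\tz^TD\tz\mid g_t\bigr)
=\kappa_3\,\E[\varphi'(\hat A_t)\mid g_t]\sum_jD_{jj}\hat w_j+\tO(1/\eta).
\end{equation}
Work conditionally on $g_t$, and let $Y_j=\sum_{l\ne j}D_{jl}\tz_l$. This variable
is independent of $\tz_j$, and $\E|Y_j|\le2L$. A first-order expansion in $\tz_j$
gives
\begin{align*}
\E[\tz_jY_j\varphi(\hat A_t)]&=\sigma_j^2\hat w_j\,\E[Y_j\varphi'(\hat A_t)]+O(L^4\hat w_j^2/\eta),\\
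\E[(\tz_j^2-\sigma_j^2)\varphi(\hat A_t)]&=\E[\tz_j^3]\,\hat w_j\,\E\varphi'(\hat A_t)+O(L^4\hat w_j^2/\eta).
\end{align*}
The sum $\sum_j\sigma_j^2\hat w_jY_j$ is a linear form in $\tz$ whose coefficient
vector has norm $O(L^2\|\hat w\|_2)$. Moreover
$\sum_jD_{jj}|\hat w_j|\le(\tr D)^{1/2}\|\hat w\|_2=\tO(\sqrt m)$. Summing over $j$
and using \eqref{post} proves \eqref{cov}.

Next we show that the conditional law of $\hat A_t$ is nearly deterministic,
although it need not be normal. Let $\hat a=a/\sqrt m$. For smooth $\chi$,
\begin{equation}\label{law}
\E[\chi(\hat A_t)\mid g_t]=\E\chi(\hat a+t\sqrt m)
+\tO\bigl(m^{-1/4}\|\chi'\|_\infty+m^{-1/2}\|\chi'''\|_\infty\bigr).
\end{equation}
By \eqref{conc}, $\hat A_t=\tz^T\hat w+t\sqrt m+\tO(m^{-1/2})$. By Step 1, the
conditional law of $z_j$ is within $\tO(m^{-1/2})$ of that of $\zeta$ in total
variation. Couple the coordinates independently with those of a fresh row
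$z^\circ$. Then $(\tz-z^\circ)^T\hat w$ is conditionally centered, with conditional
variance $\tO(m^{-1/2})$. So $\tz$ may be replaced by $z^\circ$.

Now let $\hat w^\circ=\Pi(g^\circ)/\sqrt m$ for an independent copy $g^\circ$ of $g$.
By \eqref{basic} and \eqref{move}, both $\|\hat w-\hat w^\circ\|_\infty$ and
$\|\hat w\|_2^2-\|\hat w^\circ\|_2^2$ are $\tO(m^{-1/2})$. Let $b$ be the larger of
the two squared norms. For $\|x\|_2^2\le b$ and an independent $\gamma\sim N(0,1)$,
set
\[
H(x)=\E_{z^\circ,\gamma}\,\chi\bigl(x^Tz^\circ+(b-\|x\|_2^2)^{1/2}\gamma+t\sqrt m\bigr).
\]
At $x=\hat w$ and at $x=\hat w^\circ$, the Gaussian term changes the value by
$\tO(m^{-1/4}\|\chi'\|_\infty)$. The zero-bias identity in $z_j^\circ$ and Stein's
formula in $\gamma$ show that $\partial_jH(x)$ is $x_j$ times the expected difference
of $\chi''$ at two points at distance at most $2L|x_j|$. So
$|\partial_jH(x)|\le2Lx_j^2\|\chi'''\|_\infty$, and
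\[
|H(\hat w)-H(\hat w^\circ)|\le2Lb\,\|\chi'''\|_\infty\|\hat w-\hat w^\circ\|_\infty .
\]
Averaging over $g^\circ$ proves \eqref{law}.

\paragraph{Step 5: conclusion.}
By \eqref{basic} and \eqref{move}, the three weights satisfy
\begin{equation}\label{psi}
\psi(g)=\tO(1),\qquad\|\nabla\psi(g)\|_2=\tO(1),\qquad\psi(g_t)-\psi(g)=\tO(m^{-1/2}).
\end{equation}
Take $\eta=m^{-1/6}$ and let $\Gamma(t)=\E\varphi_t(\hat a+t\sqrt m)$. Replace
$\psi(g)$ by $\psi(g_t)$ and $\varphi_t$ by $\varphi$. Condition on $g_t$, apply
\eqref{post}, \eqref{cov} and \eqref{law}, and undo the two replacements. This gives
\begin{equation}\label{onet}
\E[\psi(g)\varphi_t(\hat A_t)(\tz^TD\tz-m)]=\Gamma(t)\,\E[\psi(g)(\tr D-m)]+\tO(m^{1/3}).
\end{equation}
Stein's formula reads $\E[\psi(g)\tr D]=\E[\psi(g)g^Tw-\nabla\psi(g)^Tw]$. By
\eqref{move} and $g^Tw=Q(g_t)-tA_t$, the last expectation in \eqref{onet} is
therefore $b_\psi+\tO(1)$, where
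\[
b_\psi=\E[\psi(g)(Q(g)-m)]-\E[\nabla\psi(g)^T\Pi(g)]
\]
does not depend on $t$. Finally,
\[
\int\Gamma(t)\,dt=\frac{\E[\hat a^2-(|\hat a|-t_0\sqrt m)_+^2]}{2\sqrt m}
=\frac{1+\tO(1/m)}{2\sqrt m}.
\]
Thus $\E[\psi\rho_1]=-b_\psi/m+\tO(m^{-2/3})$. Since $\E[\psi a^2]=\E[\psi Q]$,
equations \eqref{split} and \eqref{rho2} give \eqref{key}. \qed

\section{Proof of Theorem~\ref{thm:skew}}\label{app:skew}

We keep the notation of Appendix~\ref{app:key} and allow $\kappa_3\ne0$. Let
$G(x)=\sum_jx_j\partial_j\Pi_j(x)$ and $\psi_3(g)=p^{-1/2}\sum_j(g_j^3-3g_j)$.
Integration by parts, and \eqref{conc} at $t=0$, give
\begin{equation}\label{B}
B=\E G(g)=\tfrac12\sqrt p\;\E[\psi_3(g)Q(g)],\qquad |B|\lesssim m,\qquad|\beta|\lesssim\sqrt m .
\end{equation}

\paragraph{A rough bound for all cones.}
In Step 1, $R(g_{t,j})$ and $\sigma_j^2$ are now $1+\tO(m^{-1/2})$. Steps 2 and 3 go
through, except that $\E A_t=tm+\tO(1)$ and hence $\E J\lesssim1$. In particular
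\eqref{conc}, \eqref{move} and $\xi=\tO(1)$ remain true. Splitting at $m^{1/50}$
instead of $m^{1/3}$ in \eqref{rho2} gives $|\E\xi-1|\lesssim m^{-0.48}$. Then
\eqref{sum} and \eqref{Ndec} yield, for every cone,
\begin{equation}\label{rough}
\E|N-\delta|\lesssim\delta^{0.52}.
\end{equation}

\paragraph{One step when $m\ge p^{9/10}$.}
Step 1 gives $\|\mu-tg_t\|_\infty=\tO(1/m)$, and $Dg_t=w$ by homogeneity. So
$\mu^TD\mu\le2t^2\|w\|_2^2+\tO(p/m^2)=\tO(1)$. This restores
$\E J\lesssim m^{-1/2}$, and with it \eqref{rho2} and \eqref{centered}.

The weight $\psi_3$ also satisfies \eqref{psi}, because
\[
\sqrt p\,(\psi_3(g_t)-\psi_3(g))=\sum_j\bigl(3tz_j(g_j^2-1)+3t^2z_j^2g_j+t^3z_j^3\bigr).
\]
Repeat Step 5 for all four weights with $\eta=m^{-1/8}$. Keep the $\kappa_3$ terms in
\eqref{post} and \eqref{cov}, and apply \eqref{law} to both $\varphi$ and $\varphi'$.
The right side of \eqref{onet} becomes
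\[
\Gamma(t)\bigl(b_\psi+\kappa_3t\,\E[(\psi G)(g_t)]\bigr)
+\kappa_3\Gamma_1(t)\,\E[(\psi G_1)(g_t)]+\tO(m^{3/8}),
\]
where $\Gamma_1(t)=\E\varphi'(\hat a+t\sqrt m)$ and
$G_1=m^{-1/2}\sum_j\Pi_j\partial_j\Pi_j$. Both $tG$ and $G_1$ are $\tO(\sqrt m)$, at
$g_t$ and at $g$. The $\chi^2$ divergence of the law of $g_t$ from that of $g$ is
$(\E e^{t^2\zeta\zeta^\circ})^p-1\lesssim p/m^2$, with $\zeta^\circ$ an independent
copy of $\zeta$. So $g_t$ may be replaced by $g$ in both expectations, at a cost
$\lesssim\sqrt{p/m}$. Direct integration gives
\[
\int\Gamma_1(t)\,dt=\frac{\E\hat a+\tO(\eta)}{\sqrt m}=\tO(m^{-5/8}),\qquad
\int t\,\Gamma(t)\,dt=-\frac{\E\hat a^3+\tO(1/m)}{6m},
\]
and $\E\hat a^3=\kappa_3W/m^{3/2}+\tO(m^{-1/2})$ by \eqref{basic}.

By \eqref{meyer} for the field $(g_j\Pi_j(g))_j$, we have
$G(g)=\sum_j(g_j^2-1)\Pi_j(g)+\tO(\sqrt m)$. This sum has variance $\lesssim p$ by the
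Poincar\'e inequality. Hence $\E[\psi G]=B\,\E\psi+\tO(\sqrt p)$. Altogether,
\eqref{key} is replaced by
\begin{equation}\label{keyskew}
\E[\psi\xi]=\Bigl(1+\frac\beta m\Bigr)\E\psi+\frac1m\E[\nabla\psi^T\Pi]+\tO(m^{-5/8}).
\end{equation}
With \eqref{keyskew} in place of \eqref{key}, the proof of Lemma~\ref{lem:step} shows
that $\Delta^*=\Delta+\beta/m=\tO(1)$ satisfies
\begin{equation}\label{stepskew}
|\E\Delta^*|\lesssim m^{-5/8},\qquad|\E[\Delta^{*2}+\Theta]|\lesssim m^{-1/8},\qquad
\|\Theta\|_{L^2}\lesssim m^{1/6}.
\end{equation}
It also gives \eqref{d}, with error $m^{-5/8}$ in $\E d_j$.

\paragraph{The evolution of $\beta$.}
Still let $m\ge p^{9/10}$. We have
$W'-W=3\sum_j\bw_j^2d_j+O(\sum_j|\bw_j|d_j^2+\|d\|_2^3)$. By \eqref{d} and
Cauchy--Schwarz, $\sum_j|\bw_j|\E d_j^2\lesssim m^{1/6}$. Also
$B'-B=-\frac12\sqrt p\,\E_g[\psi_3\xi]$, with $\sqrt p\le m^{5/9}$ and
$\sqrt p\,\E[\nabla\psi_3^T\Pi]=3B$. From \eqref{d}, \eqref{centered} and
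\eqref{keyskew} we obtain
\begin{align*}
\E[W'-W]&=-\frac{3W}{2m}+\tO(m^{3/8}),&\|W'-W\|_{L^2}&\lesssim m^{2/3},\\
\E[B'-B]&=-\frac{3B}{2m}+\tO(m^{-5/72}),&\|B'-B\|_{L^2}&\lesssim m^{2/9}.
\end{align*}
The event $m'<m/2$ has probability $\tO(m^{-r})$ for every $r$, and
$|\beta'|\lesssim\sqrt m$ on it. Off this event,
$(m/m')^2=1+2(1-\Delta)/m+\tO(m^{-2})$. Multiplying the three factors in
\eqref{beta}, with $|W|\le m^{3/2}$ and $|B|,|B'|\lesssim m$, gives
\begin{equation}\label{betastep}
\E[\beta'-\beta]=\Bigl(-\frac32-\frac32+2\Bigr)\frac\beta m+\tO(m^{-41/72}),\qquad
\|\beta'-\beta\|_{L^2}\lesssim m^{-5/18}.
\end{equation}

\paragraph{Conclusion.}
Now stop at $T=\min\{n:m_n<p^{9/10}\}$, and let $\beta_n=\beta(K_n)$. By
\eqref{betastep} and \eqref{sum}, $\sum_{n<T}\beta_n/m_n$ equals $\beta_0-\beta_T$
plus a martingale of $L^2$ norm $\lesssim p^{2/9}$ and a remainder of $L^1$ norm
$\lesssim p^{31/72}$. Also $|\beta_T|\lesssim p^{0.45}$, and \eqref{rough} applied
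to $K_T$ gives $\E|N-T-m_T|\lesssim p^{0.47}$. Therefore
\[
\E\Bigl|N-\delta+\beta_0-\sum_{n<T}\Delta_n^*\Bigr|\lesssim p^{0.47}=o(\sqrt{v_*}).
\]
Fix $x\in\R$, let $u=x/\sqrt{v_*}$ and
$\Psi_n=\exp(\mathrm iu\sum_{i<n}\Delta_i^*-u^2v_*(K_n)/2)$. The functional $v_*$
depends on $\zeta$ only through $\kappa_4$, and some symmetric three-point law has the
same $\kappa_4$. So Theorem~\ref{thm:main} still gives $v_*(K_n)\ge-\tO(p^{5/6})$,
and $\Psi_n$ is bounded. By \eqref{taylor} for $\Delta^*_n$, \eqref{stepskew} and
\eqref{sum},
\[
|\E\Psi_T-e^{-x^2/2}|\lesssim|u|p^{3/8}+u^2p^{7/8}+|u|^3p^{7/6}+u^4p^{4/3}\to0 .
\]
Finally, $u^2|v_*(K_T)|\lesssim u^2p^{9/10}\to0$. Thus $(N-\delta+\beta_0)/\sqrt{v_*}$
converges in law to $N(0,1)$. The distribution functions converge uniformly because
$\Phi$ is continuous. \qed

\end{document}
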